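\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ul}{\underline}
\newcommand{\uU}{\underline{U}}
\newcommand{\uz}{\underline{z}}
\newcommand{\ua}{\underline{a}}
\newcommand{\uzeta}{\underline{\zeta}}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\tO}{\widetilde O}
\newcommand{\sa}{\mathsf a}
\newcommand{\sw}{\mathsf w}
\newcommand{\pp}{\mathsf p}
\newcommand{\uu}{\mathsf u}
\newcommand{\vv}{\mathsf v}
\newcommand{\sS}{\mathsf S}
\newcommand{\vs}{\varsigma}
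\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\title[Nonlinear stability of Chapman--Jouguet detonations]{Chapman--Jouguet detonations in the ZND model: nonlinear stability without formation of singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the inviscid ZND model, we prove that a spectrally stable Chapman--Jouguet detonation of arbitrary amplitude is asymptotically orbitally stable under small perturbations that are expansive at the rear. The solution stays classical for all time in its domain of determinacy. The shock speed tends to the Chapman--Jouguet value like $t^{-2}$, with an explicit constant independent of the data. For a polytropic gas with $1<\gamma\le 3$ and a step ignition function, we prove spectral stability for every heat release. In that case the result is unconditional, and it gives global solutions of a receding piston problem in which no secondary shock forms.
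\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the large-time behavior of detonation waves of the inviscid reactive Euler equations. Blochas and Wheeler \cite{BW} proved that detonations of Majda's scalar model with small heat release are asymptotically stable among piecewise smooth solutions. They also proved that, for the Zeldovich--von Neumann--D\"oring (ZND) model, arbitrarily small smooth perturbations can form singularities. The obstruction is an undamped acoustic mode, which carries waves into the burnt gas, where they steepen. This leaves open whether a ZND detonation of physical amplitude can be stable in the classical sense at all.

We show that this does happen for detonations that sustain themselves. According to the Chapman--Jouguet (CJ) hypothesis, a detonation that is not pushed from behind settles at the speed for which the burnt gas leaves it sonically. The sonic end state makes the linearized problem singular and removes any spectral gap. It also helps at the nonlinear level: an expansion wave traps a characteristic behind the reaction zone, and outgoing waves cross this characteristic long before they can break. We use this to prove the CJ selection principle near any spectrally stable CJ wave.

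\subsection{ZND model and Chapman--Jouguet waves}
As in \cite{BW}, we write one-step combustion models in the form
\begin{equation}\label{sys}
U_t+f(U)_y=k\vec q\,\phi(U)z,\qquad z_t=-k\phi(U)z,
\end{equation}
with $U\in\R^n$, mass fraction of reactant $z$, rate $k>0$ and ignition function $\phi$. Majda's model is the case $n=1$. The ZND model for a polytropic gas, in Lagrangian coordinates, is
\begin{equation}\label{znd}
v_t-u_y=0,\quad u_t+p_y=0,\quad E_t+(pu)_y=qk\phi z,\quad z_t=-k\phi z,
\end{equation}
where $p=\Gamma(E-u^2/2)/v$, $\Gamma=\gamma-1>0$ and $q>0$. The \emph{step ignition function} is $\phi=1$ for $pv>T_i$ and $\phi=0$ otherwise.

Set $A=df$, $\varphi=k\phi$, $g=\varphi\vec q$ and $\zeta=\log z$. Consider a traveling wave of speed $\sigma>0$. For $x=y-\sigma t>0$ it equals $(U_+,1)$. For $x\le0$ it is a smooth profile $(\uU,\uz)$ with $\uz(0)=1$, tending to $(U_-,0)$ at $-\infty$. Underlined quantities are evaluated on the profile. We call it a \emph{CJ wave} if the following hold.
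\begin{itemize}
\item[(H1)] $\phi(U_+)=0$, and the eigenvalues of $A(U_+)$ are real and less than $\sigma$. Near the closure of the range of $\uU$, the functions $f,\phi$ are smooth, $\phi>0$, and $A$ has eigenvalues $\lambda_1<\dots<\lambda_n$ with $\lambda_{n-1}<\sigma$.
\item[(H2)] $\ua:=\lambda_n(\uU)-\sigma$ is positive on $(-\infty,0]$, and $\lambda_n(U_-)=\sigma$.
\item[(H3)] With $\eta_j,\xi_j$ dual left and right eigenvectors of $A$, we have $d\lambda_n\,\xi_n\ne0$ and $\eta_n\vec q\neq0$ at $U_-$, and $\eta_n(\uU(0))(\uU(0)-U_+)\ne0$.
\end{itemize}
We normalize $d\lambda_n\,\xi_n=1$ near $U_-$, and put
\begin{equation}\label{betad}
\beta=\frac{\varphi(U_-)}{2\sigma},\qquad d_*=\eta_n(U_-)(U_--U_+-\vec q).
\end{equation}

The linear stability theory of ZND waves goes back to Erpenbeck \cite{Er}; see \cite{LS,Sh} for numerical studies, including the CJ case, and \cite{Z2} for a survey. Spectral stability was proved for strong detonations in limiting regimes \cite{Z1}, and for Majda's model \cite{JY,JYZ}. With viscosity, spectral stability of strong detonations implies nonlinear stability \cite{TZ}. For the inviscid equations, global entropy solutions \cite{CW,HK} and global piston-driven classical solutions \cite{Lai,ZY} have been constructed by perturbing piecewise constant flows. Convergence to detonation waves from Riemann data in the scalar model is due to Levy \cite{Le}. Classical stability of other discontinuous waves is treated in \cite{YZ,DR,FR}; among these, \cite{DR} allows characteristic points, for scalar equations.

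On the self-sustained problem for \eqref{znd}, the literature known to us is formal or numerical. The rarefaction behind a CJ front is the Taylor--Zeldovich wave \cite{Ta}. A velocity deficit of order $t^{-2}$ was predicted in an early Los Alamos report \cite{LA}. Asymptotic descriptions of unsteady reaction zones near the CJ speed are given in \cite{BD,CD}, and the role of the limiting characteristic as an information boundary is described in \cite{KS}. We do not claim these mechanisms, or the exponent, as new. The contribution here is their proof for the full system at arbitrary amplitude.

\subsection{Local existence theory}
Let $y=\psi(t)$ be the shock, with $\psi(0)=0$, and set $s=\psi'$ and $x=y-\psi(t)$. The state ahead of the shock is $(U_+,1)$. Behind it we solve
\begin{equation}\label{frame}
\begin{aligned}
&U_t+(A(U)-s)U_x=zg(U),\qquad \zeta_t-s\zeta_x=-\varphi(U)&&(x<0),\\
&f(U)-f(U_+)=s(U-U_+),\qquad \zeta=0&&(x=0).
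\end{aligned}
\end{equation}
Data $(U_0,\zeta_0)\in C^1([-L,0])$ are \emph{compatible} if they satisfy the boundary conditions and their first time derivative, for some $s(0)$ near $\sigma$ and some $s'(0)$. Let $x=\chi(t)$ be the $n$-characteristic issued from $x=-L$. The domain of determinacy of the data up to time $T$ is
\[
\Omega_T=\{0\le t\le T,\ \chi(t)\le x\le0\}.
\]
We use the classical theory of Li and Yu \cite{LY} in the following form.

\begin{theorem}\label{local}
Compatible data close to the profile determine a unique solution $(U,\zeta)\in C^1(\Omega_T)$, $\psi\in C^2([0,T])$ of \eqref{frame}, for some $T>0$. It can be continued as long as it stays bounded in $C^1$, $U$ stays close to the profile, and $\chi$ stays away from $0$.
\end{theorem}

\subsection{Main results}
A normal mode in which the shock speed is perturbed by $e^{\lambda t}$ has components $(H,H_0)$ in $(U,\zeta)$ that solve
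\begin{equation}\label{mode}
\begin{aligned}
&\lambda H+((\ul A-\sigma)H)'=\uU'+\uz(\ul gH_0+\ul{dg}\,H),\qquad
\lambda H_0-\sigma H_0'=\uzeta'-\ul{d\varphi}\,H,\\
&(\ul A(0)-\sigma)H(0)=\uU(0)-U_+,\qquad H_0(0)=0 .
\end{aligned}
\end{equation}
For $\Re\lambda\ge0$ define
\begin{equation}\label{evans}
D(\lambda)=\lim_{x\to-\infty}e^{-\lambda\vartheta(x)}\,\ua(x)\,\ul{\eta_n}(x)H(x),\qquad \vartheta(x)=\int_x^0\frac{dx'}{\ua(x')}.
\end{equation}
The limit exists by Lemma \ref{lin}. It measures the acoustic wave that must arrive from the burnt gas to sustain the mode. Thus $D$ is Erpenbeck's stability function with the translational zero divided out. The wave is \emph{spectrally stable} if $D(\lambda)\ne0$ for $\Re\lambda\ge0$.

\begin{theorem}\label{main}
Fix a spectrally stable CJ wave and $K\ge1$. There are $L_0$ and $C$ with the following property. Let $L\ge L_0$ and $\delta=e^{-\beta L}$, and let the compatible data satisfy
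\begin{align}
&\|(U_0-\uU,\zeta_0-\uzeta)\|_{C^1([-L,0])}\le K\delta,\tag{D1}\\
&\eta_n(U_0)U_0'\ge K^{-1}e^{\beta x}\quad\text{on }[-L,-L/2],\tag{D2}\\
&\eta_n(U_-)(U_0(-L)-U_-)\le-(1+K^{-1})\,\ua(-L).\tag{D3}
\end{align}
Then:
\begin{enumerate}
\item The classical solution exists for all $t\geq 0$, and $\chi(t)\le -L+C-\delta t/C$.
\item We have $|U-\uU|+|z-\uz|\le C\delta^{1/4}$ throughout its domain, and
\[
|\psi(t)-\sigma t|\le C\delta^{3/4},\qquad|\psi''(t)|\le C\delta(1+t)^{-7/4}.
\]
As $t\to\infty$, $\psi(t)-\sigma t$ converges and $(U,z)(t,\cdot)\to(\uU,\uz)$ in $C^1$ on compact sets.
\item The shock speed obeys
\[
\lim_{t\to\infty}t^2\,(\psi'(t)-\sigma)=-\frac{\pi^2}{2\beta^2d_*}.
\]
\item There is an $n$-characteristic $\chi_*$, with $\chi_*(t)=-\beta^{-1}\log t+O(1)$ as $t\to\infty$, such that an $n$-characteristic reaches the shock if and only if it lies to the right of $\chi_*$.
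\end{enumerate}
\end{theorem}

\begin{remark}\label{half}
Conditions (D2) and (D3) say that the rear of the reaction zone is expansive and ends supersonically. They cover an open half-space of directions in an exponentially weighted norm. Indeed, let $W=(W_U,W_\zeta)\in C^1$ vanish near $0$, with $|W'|\le Ce^{\beta x}$ and $\eta_n(U_-)W_U(-\infty)<0$. Define $L$ by $3\ua(-L)=\epsilon|\eta_n(U_-)W_U(-\infty)|$. By Lemma \ref{prof}, the data $(\uU,\uzeta)+\epsilon W$ satisfy (D1)--(D3) for all small $\epsilon>0$, with $K$ depending only on $W$ and the wave.
\end{remark}

For the model studied in \cite{BW}, the spectral hypothesis can be verified.

\begin{theorem}\label{spec}
Let $1<\gamma\le3$. For all $q,k>0$ and every state $U_+$ with $p_+,v_+>0$, the CJ wave of \eqref{znd} with step ignition function is spectrally stable. Here $T_i$ is any number in the nonempty interval $(p_+v_+,\inf \ul p\,\ul v)$.
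\end{theorem}

\begin{corollary}\label{piston}
The conclusions of Theorem \ref{main} hold for all the waves of Theorem \ref{spec}. If $\mathsf M$ is the Mach number of the wave, then
\begin{equation}\label{law}
\frac{\psi'(t)-\sigma}{\sigma}\sim-\frac{8\pi^2(\gamma \mathsf M^2+1)^2}{(\gamma+1)^2(\mathsf M^4-1)}\,\frac1{k^2t^2}.
\end{equation}
Moreover, there is $b_0>0$ such that the following holds for large $L$. Place at $y=-L$ a piston with velocity $u_p\in C^1$, where
\[
u_p(0)=u_0(-L),\qquad \delta^{1/4}\le-(1+t)^{3/2}u_p'(t)\le b_0 .
\]
Then the solution extends to the whole region $t\ge0$, $-L\le y\le\psi(t)$, with $u(t,-L)=u_p(t)$. It is Lipschitz there, and $C^1$ on each side of the characteristic $\chi$.
\end{corollary}

The proof of Theorem \ref{main} uses John's decomposition of the gradient \cite{J}, applied to time derivatives. Near the sonic state the flow cannot be treated as a perturbation of the profile. We describe it instead by an autonomous planar system along characteristics. The feedback through the reaction zone is of order one. We control it by compactness and a Liouville theorem for the linearized equations. A conservation identity ties the two regions together and selects the speed.

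\subsection{Discussion and open problems}
There is no conflict with the blowup in \cite{BW}. An outgoing wave of size $\delta$ needs a time of order $1/\delta$ to break. Here the waves of that size leave the domain in a time of order $\log(1/\delta)$, and later ones are much weaker.

Theorem \ref{main} is one-sided. For perturbations of the opposite sign one expects convergence to an overdriven wave, which we do not study. Except for the piston problem, we say nothing about the flow behind $\chi$, where secondary shocks may form. It would be interesting to continue the solution there in $BV$, and to decide when such shocks stay behind $\chi_*$. For Arrhenius kinetics, spectral stability remains a hypothesis, and computations show that it depends on the parameters \cite{LS,Sh}. Reaction orders other than one, and curved fronts, are also left open.

\section{Stability for Chapman--Jouguet waves}

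In this section we prove Theorem \ref{main}. Constants $C,c>0$ depend only on the wave and on $K$, and $X\asymp Y$ means $cY\le X\le CY$. Unless stated otherwise, $o(1)$ refers to $L\to\infty$.

\subsection{Decay of the wave}

\begin{lemma}\label{prof}
We have $\ua\sim A_0e^{\beta x}$ as $x\to-\infty$, for some $A_0>0$. Rescale $x$ and $t$ so that $\beta=A_0=1$, and set $\ell=e^x$. Then $\varphi(U_-)=2\sigma$, both $\uU-U_-$ and $\uU'$ equal $\ell\,\xi_n(U_-)+O(\ell^2)$, and
\[
\ua=\ell+O(\ell^2),\qquad \uz\,\eta_n(U_-)g(U_-)=\ell^2+O(\ell^3).
\]
\end{lemma}

\begin{proof}
The profile satisfies $f(\uU)-f(U_-)-\sigma(\uU-U_-)=\sigma\vec q\,\uz$. Let $\ul\alpha=\eta_n(U_-)(\uU-U_-)$. The components $j<n$ of this identity give $\uU-U_-=\ul\alpha\,\xi_n+O(\ul\alpha^2+\uz)$. Since $\eta_nd^2f(\xi_n,\xi_n)=1$ at $U_-$, the last component gives
\[
\tfrac12\ul\alpha^2+O(|\ul\alpha|^3+|\ul\alpha|\uz+\uz^2)=\sigma\eta_n(U_-)\vec q\;\uz .
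\]
Hence $\uz\asymp\ul\alpha^2$ and $\ua=\ul\alpha+O(\ul\alpha^2)$, so $\ul\alpha>0$ near $-\infty$. Now integrate $\uzeta'=\varphi(\uU)/\sigma=2\beta+O(\uz^{1/2})$, and use $\ul{\eta_j}\uU'=\uz\,\ul{\eta_j}\,\ul g/(\ul{\lambda_j}-\sigma)$.
\end{proof}

We keep this normalization, so that $\delta=e^{-L}$, and we write $r=1/\ell$. Undoing the scaling produces the factor $\beta^{-2}$ in Theorem \ref{main}(3).

\subsection{Perturbations}
For $1\le j\le n$ let
\[
h_j=\eta_j(U)U_t,\qquad w_j=\eta_j(U)U_x,\qquad a_j=\lambda_j(U)-s .
\]
Set $h_0=\zeta_t$, $a_0=-s$, $a=a_n$, $D_j=\partial_t+a_j\partial_x$, and
\[
V=U-U_-,\qquad\alpha=\eta_n(U_-)V .
\]
A superscript $\flat$ denotes the components $1\le j<n$; for $V$ they are taken in the basis $\xi_j(U_-)$. The fields $0\le j<n$ are \emph{outgoing}. Near the profile their speeds satisfy $a_j\le-1/\Lambda$, for a fixed $\Lambda$. From \eqref{frame},
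\begin{equation}\label{alg}
h_j+a_jw_j=z\eta_jg,\qquad s\zeta_x=\varphi+h_0,\qquad |w^\flat|\le C(z+|h^\flat|),
\end{equation}
and $D_jU=zg+\sum_l(\lambda_j-\lambda_l)w_l\xi_l$. Differentiating \eqref{frame} as in \cite{J}, we obtain along characteristics
\begin{equation}\label{john}
\begin{aligned}
D_jh_j&=\textstyle\sum_{l,i=1}^nc_{jli}\,w_lh_i+s'w_j+z\eta_jg\,h_0+zb_jU_t,\\
D_jw_j&=\textstyle\sum_{l,i=1}^nc_{jli}\,w_lw_i+z\eta_jg\,\zeta_x+zb_jU_x,\\
D_0h_0&=s'\zeta_x-d\varphi\,U_t .
\end{aligned}
\end{equation}
For $C^1$ solutions these hold in the usual integral sense. Here $b_j(U)$ is a row vector and
\[
c_{jli}=(\lambda_j-\lambda_l)(d\eta_j\,\xi_l)\xi_i-\eta_j(dA\,\xi_i)\xi_l .
\]
Differentiating $\eta_jA=\lambda_j\eta_j$ gives $c_{jll}=-\delta_{jl}\,d\lambda_l\,\xi_l$. In particular $c_{jnn}=0$ for $1\le j<n$, so that
\begin{equation}\label{out}
|D_jh_j|\le C(|w|+z+|h_n|+|s'|)\,|h^\flat|+Cz(|h_0|+|h_n|+|s'|).
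\end{equation}
Near $U_-$ we have $c_{nnn}=-1$, and
\begin{align}
D_nh_n&=-\big(w_n+O(z+|h^\flat|)\big)h_n+O\big((|w|+z)(|h^\flat|+|s'|)+z|h_0|\big),\label{hn}\\
D_nw_n&=-w_n^2+z\zeta_x\eta_ng+O\big(|w|(z+|h^\flat|)\big),\label{wn}\\
D_n\alpha&=z\,\eta_n(U_-)g+O\big(|V|(z+|h^\flat|)\big),\qquad D_na=O(z+|h^\flat|+|s'|).\label{al}
\end{align}

At $x=0$, the differentiated jump conditions read
\begin{equation}\label{bc}
h_0=0,\qquad a_jh_j=s'\,\eta_j(U)(U-U_+)\quad(1\le j\le n).
\end{equation}
By (H3), $|s'|\asymp|h_n(t,0)|$. Finally, integrating the conservation law for $U+\vec qz$ and using the jump conditions gives
\begin{equation}\label{flux}
F:=f(U)-f(U_-)-sV-s\vec qz=(s-\sigma)(U_--U_+-\vec q)+\int_x^0(U_t+\vec qzh_0)\,dx'.
\end{equation}

\subsection{The linearized problem}
The linearization of \eqref{frame} at the wave is
\begin{equation}\label{linsys}
\begin{aligned}
&H_t+((\ul A-\sigma)H)_x=\mathsf s\,\uU'+\uz(\ul gH_0+\ul{dg}H),\qquad
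\partial_tH_0-\sigma\partial_xH_0=\mathsf s\,\uzeta'-\ul{d\varphi}H,\\
&(\ul A-\sigma)H=\mathsf s\,(\uU-U_+),\qquad H_0=0\qquad\text{at }x=0 .
\end{aligned}
\end{equation}
We write $H_j=\ul{\eta_j}H$ for $1\le j\le n$.

\begin{lemma}\label{lin}
\emph{(a)} For $\Re\lambda\ge0$, the limit \eqref{evans} exists, and the solution of \eqref{mode} satisfies
\[
|H^\flat|+\ell^{5/4}|H_0|\le Ce^{\Re\lambda\,\vartheta},\qquad|e^{-\lambda\vartheta}\ua H_n-D(\lambda)|\le C\ell^{3/4}.
\]
Moreover $D(0)=d_*$.

\emph{(b)} Suppose that the wave is spectrally stable. Let $(H,H_0,\mathsf s)$ be a weak solution of \eqref{linsys} for all $t<0$, with $|\mathsf s|+|H^\flat|\le C$ and $|H_0|+|H_n|\le Cr^{7/8}$. Then $\mathsf s=0$, and $(H,H_0)=0$ in $\{t<-\vartheta(x)\}$.
\end{lemma}

\begin{proof}
After mollifying in time, we may use the characteristic form of \eqref{linsys}. This is the system for $h$ in \eqref{john}, with coefficients evaluated on the profile. Put
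\[
Y_0=\ell^{5/4}H_0,\qquad Y^\flat=H^\flat,\qquad Y_n=\ua H_n,\qquad Y_{n+1}=\mathsf s .
\]
We have $\ul w^\flat=O(\ell^2)$, $\ua'-\ul w_n=O(\ell^2)$, and $c_{jnn}=0$ for $j<n$. Hence, with the convention $1/\ua_{n+1}=0$,
\[
\partial_xY_j+\ua_j^{-1}\partial_tY_j=\tfrac54\delta_{j0}Y_0+(\mathcal MY)_j,\qquad|\mathcal M(x)|\le C\ell^{1/4},\quad|\mathcal M_{ni}(x)|\le C\ell^{3/4}.
\]
Let $\tilde Y(x)$ be the function $t\mapsto Y(t-\vartheta(x),x)$ on $t<0$. Then
\begin{equation}\label{volt}
\tilde Y_j(x)=S_j(x,0)\tilde Y_j(0)-\int_x^0S_j(x,x')(\mathcal M\tilde Y)_j(x')\,dx'.
\end{equation}
Here $S_j(x,x')$ is the time delay by $\int_x^{x'}(\ua^{-1}-\ua_j^{-1})$, multiplied by $e^{-5(x'-x)/4}$ if $j=0$. The integrand of the delay vanishes for $j=n$ and is positive otherwise. Also, $\tilde Y(0)$ is $\mathsf s$ times a constant vector, whose $n$th component is nonzero by (H3).

Since $\mathcal M$ is integrable, the Volterra equation \eqref{volt} is uniquely solved by its Neumann series. Thus $\tilde Y(x)=\mathcal G(x)*\mathsf s$, where $\mathcal G(x)$ is a measure on $[0,\infty)$ of uniformly bounded total variation. As $x\to-\infty$, $\mathcal G_n(x)$ converges in total variation to a measure $\mathcal D$, at the rate $\ell^{3/4}$. Taking $\mathsf s=e^{\lambda t}$ proves the estimates in (a), and shows that $D$ is the Laplace transform of $\mathcal D$. For $\lambda=0$, \eqref{mode} integrates to
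\[
(\ul A-\sigma)H-\sigma\vec q\,\uz H_0=\uU+\vec q\,\uz-U_+-\vec q .
\]
Applying $\ul{\eta_n}$ and letting $x\to-\infty$ gives $D(0)=d_*$.

The terms of the series for $\mathcal D$ in which all indices equal $n$ sum to a nonzero multiple of the Dirac mass at $0$. In any other term, consider the first point of integration at which the index differs from $n$. The total delay has a nonzero derivative with respect to this point, so the term is absolutely continuous. Hence $\mathcal D=d_\infty\delta_0+\mathcal K$, with $d_\infty\ne0$ and $\mathcal K\in L^1(0,\infty)$.

By the Paley--Wiener theorem \cite[Chapter 2, Theorem 4.1]{GLS}, such a measure has a convolution inverse of the same form if its Laplace transform has no zero in $\Re\lambda\ge0$. In (b) we have $|Y_n|\le C\ell^{1/8}$, so $\mathcal D*\mathsf s=0$ on $t<0$. Therefore $\mathsf s=0$ and $\tilde Y=0$.
\end{proof}

\subsection{Setup of the continuity argument}
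Define
\[
\tau=t+\delta^{-1},\qquad m=\ell+\tau^{-1},\qquad\omega(t)=\delta(1+t_+)^{-7/4}(1+\delta t_+)^{-1/2},
\]
and $\omega_*(t,x)=\omega(t-\Lambda|x|)$. The weight $\omega_*$ is nondecreasing along outgoing characteristics. We have
\begin{equation}\label{om}
\tau^{-11/4}\le\omega\le\tau^{-1},\qquad\omega\le\omega_*\le C(1+|x|)^{9/4}\omega,
\end{equation}
and $\omega\le C\delta^{1/2}\tau^{-9/4}$ for $t\ge c/\delta$. The quantities to be bounded are
\[
\cN(T)=\sup_{\Omega_T}\frac{|h^\flat|+\ell|h_0|+\ell|h_n|}{\omega_*},\qquad\cS(T)=\sup_{t\le T}\frac{|s'|}{\omega}\le C\cN(T).
\]
By (D1) and \eqref{alg}, at $t=0$ we have
\begin{equation}\label{init}
|h^\flat|+|h_0|\le C\delta,\qquad|h_n|\le C\delta\ell .
\end{equation}

Let $\cZ=\Omega_T\cap\{r\le\tau^2\}$, and fix a small $\eps_0>0$. Until Section \ref{final} we assume that $L$ is large and that
\begin{itemize}
\item[(B1)] $\cN(T)\le L$;
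\item[(B2)] $|U-\uU|\le\eps_0$ and $|w_n|\le Lm$ in $\Omega_T$;
\item[(B3)] $|\zeta-\uzeta|\le1$ and $|\alpha|\le m\log^2\tau$ in $\cZ$;
\item[(B4)] $\log(\tau/L)\le|\chi(t)|\le2L\delta\tau$ for $t\le T$.
\end{itemize}
These inequalities are strict at $T=0$. Traced backward, outgoing characteristics stay in $\Omega_T$ and reach $x=0$ or $t=0$ within time $\Lambda|x|$. By (B2), $D_0(\zeta-\uzeta)=O(\eps_0)$. By (B4), $t-\Lambda|x|\ge t/2-2\Lambda L$, so $\omega_*\le CL^{9/4}\omega$. Hence, in $\Omega_T$,
\begin{equation}\label{crude}
z\le C\ell^{3/2},\qquad|h^\flat|+\ell|h_0|+\ell|h_n|+|s'|\le CL^4\omega,\qquad|w|\le CL^4m .
\end{equation}
We write $\tO(X)$ for a quantity bounded by $C(\log\tau)^CX$. Note that $L\le\log\tau$, and that $|x|\le2\log\tau$ in $\cZ$.

\begin{lemma}\label{amp}
In $\cZ$,
\begin{gather}
|s-\sigma|+|U_t|+|h_0|=\tO(\omega^{2/3}),\qquad|V^\flat|\le C(\alpha^2+\ell^2)+\tO(\omega^{2/3}),\label{amp1}\\
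|V|\le CL^4\ell+\tO(\omega^{1/3}),\qquad|\zeta-\uzeta|\le\delta^{1/4}.\label{amp2}
\end{gather}
Moreover $|U-\uU|\le\delta^{1/4}$ in $\Omega_T$.
\end{lemma}

\begin{proof}
Let $I$ be the integral in \eqref{flux}. We have
\[
F=(A(U_-)-\sigma)V+O(|V|^2+|s-\sigma||V|+z),
\]
and $d_*=D(0)\neq0$. Taking components in \eqref{flux} therefore gives, wherever $|V|\le2\eps_0$,
\begin{equation}\label{sel}
|V^\flat|+|s-\sigma|\le C(\alpha^2+z+|I|).
\end{equation}
Define $x_*(t)$ by $e^{x_*}=\omega^{1/3}\ge\tau^{-11/12}$. This point is in $\cZ$ by (B4). For $x\ge x_*$, \eqref{crude} shows that $U_t$ and $I$ are $\tO(\omega^{2/3})$. At $x_*$, (B3) and \eqref{sel} then give $s-\sigma=\tO(\omega^{2/3})$ and $V=\tO(\omega^{1/3})$. Integrating the bound on $w$ from $x_*$ proves the first half of \eqref{amp2}.

For $x\le x_*$ in $\cZ$, both $a$ and $w_n$ are now $\tO(\omega^{1/3})$, so $h_n=\tO(\omega^{2/3})$ by \eqref{alg}. Thus $U_t$ and $I$ are $\tO(\omega^{2/3})$ in all of $\cZ$, and \eqref{sel} bounds $V^\flat$. Where $|V|>2\eps_0$ we have $\ell\ge c$, and the bound is trivial.

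The backward $0$-characteristic from a point of $\cZ$ stays in $\cZ$. At its starting point, $|h_0|\le C\omega_*$ by \eqref{bc} and \eqref{init}. The last equation of \eqref{john}, with $s\zeta_x=\varphi+h_0$ and $\int|s'|\le CL\delta$, gives $h_0=\tO(\omega^{2/3})$.

For $x\ge-L/2$, integrating $U_t$ in time gives $|U-\uU|\le CL^4\delta^{1/2}$. For $x\le-L/2$, integrating $w$ in space and using (B4) gives the same bound. Finally,
\begin{equation}\label{zx}
(\zeta-\uzeta)_x=O(|U-\uU|)+\tO(\omega^{2/3})\quad\text{in }\cZ .
\end{equation}
Integrate from $x=0$, using the bound on $V$ in \eqref{amp2} for $x\le-L/2$. This gives $|\zeta-\uzeta|\le CL^5\delta^{1/2}+\tO(\tau^{-1/3})\le\delta^{1/4}$.
\end{proof}

Let $\cE(t)=(\log\tau)^{C_1}\omega^{2/3}$, with $C_1$ so large that $\cE$ dominates the finitely many terms $\tO(\omega^{2/3})$ that occur. Then $\int_0^\infty\cE\,dt\le\delta^{1/2}$. Also $\tau\cE=o(1)$ for $t\ge c/\delta$, and $\tau\cE\to0$ as $t\to\infty$.

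\subsection{Characteristics}
Let $R$ be a large constant. For $x\ge-R$, Lemma \ref{amp} gives $a\ge c(R)>0$. Every point with $x<-R$ therefore lies on an $n$-characteristic $X(t)$ that started in $[-L,-R)$ and has stayed in $x<-R$. Along it, introduce the slow time $d\vs=\ell\,dt$ and the ratios
\[
\sa=\alpha/\ell,\qquad\sw=w_n/\ell .
\]
By (D1), (D2) and Lemma \ref{prof}, initially
\begin{equation}\label{ainit}
|\sa-1|\le C(e^{-R}+\delta r),\qquad\sw\asymp1 .
\end{equation}
Fix a large $M_0$, independent of $R$, with $|\sa|\le M_0/2$ initially. The \emph{sonic phase} of the characteristic lasts until $X=-R$, $\sa=-M_0$ or $t=T$. If $\sa$ reaches $-M_0$, we say that the characteristic \emph{escapes}. Fix $\eps_1=\min(10^{-3},1/(4K))$.

\begin{lemma}\label{sonic}
If $R$ and then $L$ are large, the following holds in the sonic phase. We have $|\sa|\le M_0$, $\sw\asymp1$, $r\le C\tau$, and
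\begin{equation}\label{ode}
\frac{dX}{d\vs}=\sa+p_0,\qquad\frac{d\sa}{d\vs}=1-\sa^2+p_1,\qquad\frac{d\sw}{d\vs}=2-\sa\sw-\sw^2+p_2,
\end{equation}
where
\begin{equation}\label{pi}
|p_i|\le C(\ell+|\zeta-\uzeta|+\cE/\ell).
\end{equation}
Up to a set of slow times of measure at most $C$, the phase consists of an interval $I_-$ followed by a terminal interval $I_+$, either of which may be empty, with
\[
|\sa+1|+|\sw-2|\le\eps_1\ \text{ on }I_-,\qquad|\sa-1|+|\sw-1|\le\eps_1\ \text{ on }I_+ .
\]
Once $\sa\le-1-\eps_1$, the characteristic escapes within a bounded slow time, unless $t=T$ occurs first.
\end{lemma}

\begin{proof}
Let $M$ be large in terms of $M_0$, and suppose that $|\sa|\le M_0$, $M^{-1}\le\sw\le M$ and $r\le M\tau$. Then the characteristic lies in $\cZ$, and Lemma \ref{amp} gives
\[
|V|\le C\ell+\cE,\qquad a=\alpha+O(\ell^2+\cE),\qquad\zeta_x=2+O(\ell+\cE).
\]
Also $h^\flat=\tO(\omega)$ and $r\omega\le M$. Inserting these bounds and Lemma \ref{prof} in \eqref{wn} and \eqref{al} gives \eqref{ode} and \eqref{pi}, with constants independent of $R$. Since $|dr/dt|\le M_0+1+C\cE r$, Gronwall's lemma improves the bound $r\le M\tau$.

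Each $p_i$ is the sum of a term $O(e^{-R}+\delta^{1/4})$ and a term whose $L^1(d\vs)$ norm is $O(\delta^{1/2})$. Subtracting the primitives of the latter from the unknowns changes them by $O(\delta^{1/2})$. We may therefore argue as if the $p_i$ were uniformly small.

The interval $[2/M,M/2]$ is then invariant for $\sw$. Outside small neighborhoods of $\pm1$, $d\sa/d\vs$ has the sign of $1-\sa^2$ and is bounded away from zero. So $\sa\le M_0$, and $\sa$ spends a bounded slow time outside these neighborhoods. It cannot return to the neighborhood of $-1$ after leaving it, and it cannot leave that of $+1$. In the two neighborhoods, $d\sw/d\vs$ is close to $(2-\sw)(1+\sw)$ and to $(1-\sw)(2+\sw)$, respectively. The remaining claims follow.
\end{proof}

We now fix $R$. Let $\vs_+$ be the beginning of $I_+$, or the end of the phase if $I_+$ is empty. By the first equation of \eqref{ode},
\begin{equation}\label{geom}
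r(\vs')\le Cr(\vs)e^{-|\vs-\vs'|/2}\qquad\text{if }\vs'\le\vs\le\vs_+\ \text{ or }\ \vs_+\le\vs\le\vs'.
\end{equation}
Since $dt=r\,d\vs$, it follows that
\begin{equation}\label{arrive}
t+r\asymp r\ \text{ before }\vs_+,\qquad t+r\asymp r(\vs_+)\ \text{ after }\vs_+ .
\end{equation}

\begin{lemma}\label{escape}
Suppose that a characteristic escapes at time $t_e$, and let $\tau_e=\tau(t_e)$. Then $t_e\ge c/\delta$, and for $t\ge t_e$,
\[
-a\asymp\tau_e^{-1},\qquad r\ge c\,\tau_e\,e^{c(t-t_e)/\tau_e},\qquad w_n\asymp\tau^{-1}.
\]
\end{lemma}

\begin{proof}
Initially $\sa\le1/2$, so $r(0)\ge c/\delta$ by \eqref{ainit}. The interval $I_+$ is empty, so $r\asymp\tau$ up to $t_e$, by \eqref{geom} and \eqref{arrive}. Reaching $-M_0$ takes a slow time at least $c$, whence $t_e\ge c/\delta$. With $\ell_e=\ell(t_e)\asymp1/\tau_e$, we get $a(t_e)=-(M_0+o(1))\ell_e$.

We have $z\le C\ell^2$ in $\cZ$ and $z\le C\tau^{-3}$ outside $\cZ$. So \eqref{al} gives $|D_na|\le C_0\ell^2+\tO(\omega)$, where $C_0$ depends only on the wave. As long as $a\le-M_0\ell_e/2$, the total change of $a$ after $t_e$ is thus at most $(C_0/M_0+o(1))\ell_e$. As $M_0$ is large, this inequality persists, and the first two claims follow. In particular $\ell\le C/\tau$.

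Now \eqref{wn} and \eqref{crude} give
\[
\tau D_n(\tau w_n)=\tau w_n-(\tau w_n)^2+\tau^2z\zeta_x\eta_ng+o(1).
\]
The third term on the right lies in $[0,C]$ in $\cZ$. Outside $\cZ$ it is $o(1)$, because there $|z\zeta_x|\le C\tau^{-3}+CL^4\omega/\tau$. Since $\tau w_n\asymp1$ at $t_e$, it remains so.
\end{proof}

These lemmas improve (B2)--(B4), as we now check. For $x\ge-R$, \eqref{alg} bounds $w_n$ by a constant. In the sonic phase, $|\alpha|+|w_n|\le C\ell$. After escape and inside $\cZ$, \eqref{amp1} gives $|\alpha|\le C/\tau_e$, while the lower bound on $r$ forces $\tau/\tau_e\le C\log\tau$. Hence
\begin{equation}\label{impr}
|w_n|\le Cm\ \text{ in }\Omega_T,\qquad|\alpha|\le Cm\log\tau\ \text{ in }\cZ .
\end{equation}
By (D3), the characteristic $\chi$ starts with $\sa\le-1-\eps_1$. It therefore escapes with $\tau_e\asymp1/\delta$, unless $T$ is reached first. In either case,
\begin{equation}\label{chi}
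L-C+c\delta t\le|\chi(t)|\le L+C+C\delta t .
\end{equation}

\subsection{Estimates}
It remains to improve (B1). We write $\cN=\cN(T)$.

\begin{proposition}\label{incoming}
In $\Omega_T$ we have $|h_0|+|h_n|\le C(1+\cN)\,r^{7/8}\omega_*$.
\end{proposition}

\begin{proof}
We first bound $h_n$. For $x\ge-R$ this follows from the definition of $\cN$. After escape, \eqref{alg} and Lemma \ref{escape} give $|h_n|\le C\tau_e^{-2}$, while $r^{7/8}\omega\ge c\tau_e^{-15/8}$ by \eqref{om}.

Consider the sonic phase. There $r|h^\flat|\le Lr\omega_*\le C(1+|x|)$. Indeed, $r\omega_*\le\delta^{1/2}$ if $|x|\le L/2$, and $r\omega_*\le C\tau\omega_*\le C$ in all cases. Thus \eqref{hn} becomes
\[
\frac{dh_n}{d\vs}=-(\sw+p_3)h_n+O\big(\cN(1+|x|)^{13/4}\omega(t)\big),
\]
where $p_3$ satisfies \eqref{pi}.

We compare $h_n$ with $\varpi=r^{7/8}\omega(t+r)$. By \eqref{arrive}, before $\vs_+$ this weight is comparable to $r^{7/8}\omega(r)$, which decreases no faster than $r^{-11/8}$ as $r$ grows. After $\vs_+$ it is comparable to a constant times $r^{7/8}$. The damping rate $\sw$ is close to $2>11/8$ on $I_-$, and close to $1>7/8$ on $I_+$. Therefore, for $\vs'\le\vs$,
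\[
\exp\Big(-\int_{\vs'}^{\vs}(\sw+p_3)\Big)\varpi(\vs')\le C\varpi(\vs)\,e^{-(\vs-\vs')/10}.
\]
Initially $|h_n|\le C\varpi$, by \eqref{init}. Since $r\le C\tau$, we also have
\[
\frac{(1+|x|)^{13/4}\omega(t)}{\varpi}\le C(1+|x|)^{13/4}r^{-7/8}\Big(1+\frac r{1+t}\Big)^{7/4}\le C+\frac{Cr}{(1+t)^{7/4}} .
\]
The last term has a bounded integral in $\vs$, because $r\,d\vs=dt$. Duhamel's formula gives $|h_n|\le C(1+\cN)\varpi\le C(1+\cN)r^{7/8}\omega$.

For $h_0$, integrate the last equation of \eqref{john}. Along a $0$-characteristic $\omega_*$ is nondecreasing, and $\int r^{7/8}dt$ is bounded by $C$ times the final value of $r^{7/8}$.
\end{proof}

\begin{proposition}\label{reduce}
We have $\cN(T)\le C^{1+T}$ and $\cN(T)\le C(1+\cS(T))$.
\end{proposition}

\begin{proof}
Let $\cN_{R'}$ be the supremum defining $\cN$, restricted to $x\ge-R'$. Integrate \eqref{out} backward from a point with $x\le-R'$, until $x=-R'$ or $t=0$. By \eqref{impr}, the factor multiplying $|h^\flat|$ is at most $C\ell+CL^4/\tau$. The elapsed time is at most $2\Lambda L\delta\tau$, so the integral of this factor is at most $Ce^{-R'}+o(1)$. The last term of \eqref{out} is at most $C\ell^{1/2}\cN\omega_*$. Together with Proposition \ref{incoming}, this gives
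\[
\cN\le C(1+\cN_{R'})+(Ce^{-R'/8}+o(1))\,\cN ,
\]
with $C$ independent of $R'$. Fix $R'$ so that $\cN\le C(1+\cN_{R'})$. This holds with $T$ replaced by any earlier time.

In a bounded range of $x$, we have $\omega_*\asymp\omega$, all speeds are bounded away from zero, and
\begin{equation}\label{near}
|D_jh_j|\le C(|h|+|s'|),\qquad0\le j\le n .
\end{equation}
Integrate \eqref{near} over a time interval of length $\theta\le1$, first for $j=n$ and then, using \eqref{bc}, for $j<n$. We obtain
\[
\cN_{R'}(t+\theta)\le C\cN(t)+C\theta\,\cN(t+\theta).
\]
For a fixed small $\theta$, it follows that $\cN(t+\theta)\le C(1+\cN(t))$. This proves the first bound.

Next integrate \eqref{near} in the $x$ direction, starting from \eqref{bc}. There is a constant $T_1$ such that
\[
|h(t,x)|\le C\sup_{|t'-t|\le T_1}|s'(t')|\qquad\text{for }x\ge-R',\quad T_1\le t\le T-T_1 .
\]
If $T\ge2T_1$, we get $\cN_{R'}(T-T_1)\le C(1+\cS(T))$, and finitely many steps of length $\theta$ give the second bound. If $T\le2T_1$, the first bound suffices.
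\end{proof}

\begin{proposition}\label{compact}
If $L$ is large enough, then $\cS(T)\le C$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence of solutions satisfying (B1)--(B4), with $L_N\to\infty$ and $\cS_N=\cS(T_N)\to\infty$. Decreasing $T_N$, we may assume that the supremum is attained at $T_N$. By Proposition \ref{reduce}, $T_N\to\infty$.

Translate $T_N$ to $t=0$, and divide $h$ and $s'$ by $\cS_N\omega(T_N)$. Call the results $h^N$ and $\mathsf s^N$. Then $|\mathsf s^N(0)|=1$, so $|h_n^N(0,0)|\ge c$. Moreover, $\omega_*(T_N+t,x)/\omega(T_N)\to1$ locally uniformly. By Propositions \ref{incoming} and \ref{reduce}, on each compact subset of $\{t\le0,\ x\le0\}$ and for $N$ large,
\begin{equation}\label{bounds}
|\mathsf s^N|+|(h^N)^\flat|\le C,\qquad|h^N_0|+|h^N_n|\le Cr^{7/8},
\end{equation}
with $C$ independent of the set.

By Lemma \ref{amp}, \eqref{crude} and \eqref{alg}, $(U,\zeta,s)$ converges to $(\uU,\uzeta,\sigma)$ in $C^1$ on compact sets. The time derivative of \eqref{frame}, written in conservation form, is linear in $(U_t,\zeta_t,s')$, and its coefficients converge to those of \eqref{linsys}. Hence every weak-$*$ limit solves \eqref{linsys}. By Lemma \ref{lin}(b), $\mathsf s^N\rightharpoonup0$, and $h^N\rightharpoonup0$ in $\{t<-\vartheta(x)\}$.

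Fix $R''>0$. Let $X_N$ be the $n$-characteristic ending at $(0,0)$, restricted to $x\ge-R''$. It converges in $C^1$ to the curve $t=-\vartheta(x)$. We claim that, for $0\le j<n$ and continuous $b$,
\begin{equation}\label{trace}
\int b(t)\,h_j^N(t,X_N(t))\,dt\to0 .
\end{equation}
Fix a small $\theta>0$, and discard a final piece of the curve of length $O(\theta)$. Since $D_jh_j^N$ is bounded, we may replace $h_j^N$ by its average over a backward $j$-characteristic segment of duration $\theta$. The total error is $O(\theta)$. These segments are transversal to $X_N$, and the speeds converge in $C^1$. The resulting expression is thus the integral of $h_j^N$ against a function that converges in $L^1$ to one supported in $\{t\le-\vartheta(x)\}$. It tends to zero, and letting $\theta\to0$ proves \eqref{trace}.

Now solve the equation for $h_n^N$ in \eqref{john} along $X_N$. Its coefficients converge uniformly. By \eqref{trace}, the terms containing $\mathsf s^N$ or $h^N_j$, $j<n$, contribute nothing in the limit. The limiting coefficient of $h_n$ is $-\ua'+O(\ell^2)$, and $dt=dx/\ua$. The corresponding integrating factor from $x=-R''$ to $x=0$ is therefore at most $Ce^{-R''}$, with $C$ independent of $R''$. By \eqref{bounds},
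\[
c\le\limsup_N|h_n^N(0,0)|\le Ce^{-R''}e^{7R''/8}.
\]
This is false for large $R''$.
\end{proof}

\subsection{Final steps}\label{final}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Existence and convergence.} For large $L$, Lemma \ref{amp}, \eqref{impr}, \eqref{chi} and Propositions \ref{reduce} and \ref{compact} give (B1)--(B4) with strict inequalities. By Theorem \ref{local} and continuity, the solution is global and $\cN\le C$. This proves (1), together with the bounds on $U$, $z$ and $\psi''$ in (2).

By \eqref{amp1}, $s\to\sigma$. Hence $|s-\sigma|\le C(1+t)\omega$, and the integral of this function is $O(\delta^{3/4})$. For bounded $x$, the derivatives $U_t$ and $\zeta_t$ are integrable in time. So $(U,\zeta)$ converges locally uniformly to a Lipschitz steady solution of speed $\sigma$, with boundary value $(\uU(0),0)$. Since $\ua>0$, uniqueness for the profile equation identifies the limit with $(\uU,\uzeta)$. The derivatives converge by \eqref{alg}. This proves (2).

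From now on the solution is fixed, and limits are taken for large times. By \eqref{zx}, \eqref{amp2} and dominated convergence, $\zeta-\uzeta\to0$ uniformly in $\cZ$. The errors \eqref{pi} thus tend to zero when $t\to\infty$ and $\ell\to0$.

\emph{The limiting characteristic.} The starting points of the $n$-characteristics that reach the shock form a relatively open interval $(x_H,0]$. Let $\chi_*$ start at $x_H$. Escape is an open condition by the last claim of Lemma \ref{sonic}, so $\chi_*$ does not escape. It stays in the sonic phase forever, and this takes infinite slow time because $r\le C\tau$. Its interval $I_+$ must then be empty, so $\sa$ stays near $-1$ and $r\to\infty$. The equilibrium $-1$ is repelling and $p_1\to0$, so $\sa\to-1$. Hence $dr/dt\to1$, which proves (4).

\emph{The shock speed.} Consider the $n$-characteristic that reaches the shock at a large time $T$. If $\sa$ did not vanish in its sonic phase, $I_-$ would be empty, and \eqref{arrive} would give $T\le C/\delta$. So $\sa=0$ at some time $t_1$, which we take as the origin of slow time. Let $r_1=r(t_1)$. Lemma \ref{sonic} and \eqref{geom} give
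\[
r\le Cr_1e^{-|\vs|/2},\qquad r_1\asymp t_1\asymp T .
\]
On bounded intervals of slow time, the errors in \eqref{ode} tend to zero as $T\to\infty$. Hence $\sa\to\tanh\vs$ and $r/r_1\to1/\cosh\vs$. Crossing $[-R,0]$ takes a bounded time, so dominated convergence gives
\begin{equation}\label{pitime}
\frac T{r_1}\to\int_{\R}\frac{d\vs}{\cosh\vs}=\pi .
\end{equation}

We now follow $F$, defined in \eqref{flux}, along this characteristic. A direct computation gives
\[
D_nF=\sum_{1\le j<n}(\lambda_j-\lambda_n)h_j\xi_j-s'(V+\vec qz)-\lambda_n\vec q\,zh_0 ,
\]
in which $h_n$ does not appear. For $t\geq t_1$ we have $|V|\le C\ell$, and so $\eta_n(U_-)\xi_j(U)=O(\ell)$ for $j<n$. Thus $\eta_n(U_-)D_nF=\ell\,\tO(\omega)$. Since $\int_{t_1}^T\ell\,dt\le C\log T$ and $\omega=O(T^{-9/4})$, the quantity $\eta_n(U_-)F$ changes by $o(T^{-2})$ between $t_1$ and $T$.

At time $T$ it equals $d_*(s(T)-\sigma)$, by \eqref{flux}. At time $t_1$ we have $\alpha=0$, so $|V|+|s-\sigma|=o(1/r_1)$ by \eqref{amp1}. By Lemma \ref{prof}, its value there is
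\[
-s\,\eta_n(U_-)\vec q\,z+o(r_1^{-2})=-\tfrac12r_1^{-2}(1+o(1)).
\]
With \eqref{pitime}, we obtain $d_*T^2(s(T)-\sigma)\to-\pi^2/2$. This proves (3).
\end{proof}

\section{Application to the ZND model}

In this section we prove Theorem \ref{spec} and Corollary \ref{piston}.

\subsection{Existence of the wave}
The eigenvalues of \eqref{znd} are $0$ and $\pm\mathsf c$, where $\mathsf c^2=\gamma p/v$. By Galilean invariance and scaling, we may take $u_+=0$, $\sigma=v_-=1$ and $k=2$. The sonic condition is then $p_-=1/\gamma$. The jump conditions and the profile equations give
\[
\ul v=1-\theta,\qquad\ul u=\theta_0+\theta,\qquad\ul p=\frac1\gamma+\theta,\qquad\Gamma q\uz=\frac{\gamma+1}2\theta^2,\qquad\theta=\theta_0e^x .
\]
The state $U_+$ corresponds to $\theta=-\theta_0$. The number $\theta_0\in(0,1/\gamma)$ is the unique solution of
\[
\frac q{\gamma p_+v_+}=\frac{(\gamma+1)\theta_0^2}{2\Gamma(1-\gamma\theta_0)(1+\theta_0)},
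\]
and $\theta_0=(\mathsf M^2-1)/(\gamma \mathsf M^2+1)$.

The product $pv$ is concave in $\theta$, and it is larger at $0$ and at $\theta_0$ than at $-\theta_0$. Thus $p_+v_+<\inf\ul p\,\ul v$. Since $\ul{\mathsf c}^2=(1+\gamma\theta)/(1-\theta)$, (H1) and (H2) hold. The covector $\eta_3$ is a positive multiple of $dp+\mathsf c\,du$, and it equals $\frac{\gamma+1}4(dp+du)$ at $U_-$. So $\eta_3\vec q>0$. At the shock,
\[
(dp+\mathsf c\,du)(\uU(0)-U_+)=2\theta_0\Big(\frac{1+2\theta_0-\gamma\theta_0}{1-\theta_0}+\ul{\mathsf c}(0)\Big)>0,
\]
so (H3) holds as well. Finally $U_--U_+-\vec q=\theta_0(-1,1,1/\gamma)$. Restoring the unit of speed, we find
\begin{equation}\label{dstar}
d_*=\frac{\gamma+1}4\theta_0(2-\Gamma\theta_0)\,\sigma=\frac{(\gamma+1)^2(\mathsf M^4-1)}{4(\gamma \mathsf M^2+1)^2}\,\sigma>0 .
\end{equation}

\subsection{Spectral stability}

\begin{proof}[Proof of Theorem \ref{spec}]
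We have $D(0)=d_*\ne0$, so let $\Re\lambda\ge0$ and $\lambda\ne0$. Put
\[
\nu=\Gamma\theta,\quad P=1+\gamma\theta,\quad\kappa=1+2\nu,\quad\varrho=\frac{(\gamma+1)\theta}P=1-\ul{\mathsf c}^{-2},\quad\Delta=\lambda^2+2\lambda+2 .
\]

\emph{Step 1: reduction to a homogeneous system.} Since $d\varphi=0$ on the profile, \eqref{mode} gives $H_0=2(1-e^{\lambda x})/\lambda$. The function $G=H-\uU'/\lambda$ solves
\[
\lambda G+((\ul A-1)G)'=-\frac4\lambda\vec q\,\uz e^{\lambda x},\qquad(\ul A(0)-1)G(0)=\uU(0)-U_+-\frac2\lambda\vec q .
\]
Let $(\vv,\uu,\pp)$ be the corresponding perturbations of $(v,u,p)$, and let $\cT=\lambda-\partial_x$. The equations become
\begin{equation}\label{prim}
\cT\vv=\uu',\qquad\cT\uu=-\pp',\qquad\ul v\,\cT\pp+P\,\cT\vv+\gamma\theta\pp-\theta\vv=-\frac2\lambda(\gamma+1)\theta^2e^{\lambda x}.
\end{equation}
With $\sS=\ul v\,\pp+P\vv$, the conditions at $x=0$ are
\[
\uu+\vv=\pp-\uu=2\theta,\qquad\sS=4\Gamma\theta^2+(\gamma+1)\theta^2/\lambda .
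\]
Substitution shows that \eqref{prim} has the bounded particular solution
\[
(\vv,\uu,\pp)=-\frac{2e^{\lambda x}}{\lambda\Delta}\big(\lambda(\lambda+2)-(\lambda+1)^2\theta,\ (\lambda+1)\theta,\ \theta\big).
\]
Subtract it, and keep the notation $(\vv,\uu,\pp,\sS)$ for the difference. This solves the homogeneous form of \eqref{prim}, and at $x=0$,
\begin{equation}\label{bdry}
B_1\pp=\theta\Big(A_1-B_1\frac{\lambda+2}\Delta\Big),\qquad\pp-\uu=2\theta\frac{(\lambda+1)^2}\Delta,\qquad\sS=A_2+B_2\frac{\lambda+2}\Delta,
\end{equation}
where
\[
A_1=4(1+\theta),\qquad B_1=2\theta+\nu,\qquad A_2=4\nu\theta,\qquad B_2=2+2\nu-\nu\theta .
\]

\emph{Step 2: a monotone quadratic form.} The homogeneous equations imply
\[
(1-\varrho)\cT\pp+\uu'=\frac\theta{P^2}\sS-\frac{\varrho(1+\nu)}P\pp,\qquad\cT\sS=-\nu\Big(\varrho\pp+\frac \sS P\Big).
\]
Define
\[
\cQ=\varrho|\pp|^2-|\pp-\uu|^2-\iota|\sS|^2,\qquad\iota=\frac\theta{(\gamma+1)P\kappa}.
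\]
Using $\varrho'=\varrho/P$ and $\iota'/\iota=1/P-2\nu/\kappa$, we find
\begin{align*}
-\cQ'={}&2\Re\lambda\,\big(|\uu|^2+(1-\varrho)|\pp|^2+\iota|\sS|^2\big)\\
&+\frac{\varrho\kappa}P|\pp|^2-\frac{2\theta(\kappa-\nu\theta)}{P^2\kappa}\Re(\sS\bar\pp)+\frac{\iota(\kappa^2-2\nu P)}{P\kappa}|\sS|^2 .
\end{align*}
The second line is nonnegative, because $\varrho\iota=\theta^2/(P^2\kappa)$ and
\[
\kappa(\kappa^2-2\nu P)-(\kappa-\nu\theta)^2=\nu^2(2\kappa-\theta^2)\ge0 .
\]
Also $\cQ\le(\ul{\mathsf c}-1)(|\uu|^2+(1-\varrho)|\pp|^2)$, and $\ua=\ul{\mathsf c}-1$. Hence $-\cQ'\ge2\Re\lambda\,\cQ/\ua$.

If $\cQ(0)>0$, it follows that $\cQ(x)\ge\cQ(0)e^{2\Re\lambda\,\vartheta(x)}$. Then $|\pp|$ is bounded below by a positive multiple of $e^{-x/2}e^{\Re\lambda\,\vartheta}$. If $D(\lambda)=0$, on the other hand, Lemma \ref{lin}(a) gives $|\pp|=O(e^{-x/4}e^{\Re\lambda\,\vartheta})$. So it suffices to prove that $\cQ(0)>0$.

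\emph{Step 3: the sign at the shock.} All coefficients are now evaluated at $x=0$. By \eqref{bdry}, $\cQ(0)$ is a positive multiple of
\begin{equation}\label{poly}
|A_1\Delta-B_1(\lambda+2)|^2-4B_1P|\lambda+1|^4-\kappa^{-1}|A_2\Delta+B_2(\lambda+2)|^2 .
\end{equation}
For $\lambda=i\sqrt X$ with $X\ge0$, this equals $c_2X^2-c_1X+c_0$, where
\begin{gather*}
c_2=A_1^2-4B_1P-A_2^2/\kappa,\qquad c_1=8B_1P-B_1^2+B_2^2/\kappa,\\
c_0=4\big[(A_1-B_1)^2-B_1P-(A_2+B_2)^2/\kappa\big].
\end{gather*}
We have $\theta+\nu<1$, and $\nu\le2\theta$ because $\gamma\le3$. Therefore
\[
P\le2,\qquad B_1\le\min(2,4\theta),\qquad\nu\theta\le\tfrac14,\qquad\nu\le\tfrac23 .
\]
These give
\[
c_2\ge(4+B_1)^2-8B_1-1\ge15,\qquad c_1\le16B_1-B_1^2+\frac{4(1+\nu)^2}{1+2\nu}\le33 .
\]
With $j=2\theta-\nu\ge0$, we also have
\[
(A_1-B_1)^2-B_1P\ge(4+j)^2-2(j+2\nu)\ge\frac{40}3,\qquad\frac{(A_2+B_2)^2}\kappa\le\frac{(\kappa+7/4)^2}\kappa\le\frac{121}{16},
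\]
the last bound holding because $1\le\kappa\le7/3$. Thus $c_0\ge23$. Since $33^2<4\cdot15\cdot23$, the expression \eqref{poly} is positive on the imaginary axis.

The quadratic polynomial $A_1\Delta-B_1(\lambda+2)$ has positive coefficients, so it has no zero in $\Re\lambda\ge0$. Divide the sum of the two subtracted terms in \eqref{poly} by the first term. The quotient is subharmonic in this half-plane and continuous up to infinity. It is less than $1$ on the boundary, including at infinity because $c_2>0$. By the maximum principle it is less than $1$ everywhere, so $\cQ(0)>0$.
\end{proof}

\subsection{Proof of the corollary}
Theorems \ref{main} and \ref{spec}, with \eqref{betad} and \eqref{dstar}, give the first assertion and \eqref{law}. It remains to construct the flow between the piston and $\chi$.

Translate $y$ so that the piston is at $y=0$, and write the characteristic $\chi$ as $y=Y(t)$. The solution is known on this curve. The problem in the angle $0\le y\le Y(t)$ has a unique local $C^1$ solution, which continues as long as it stays bounded in $C^1$ and near $U_-$ \cite{LY}. The components $w_1,w_2$ are continuous across $Y$, since they are determined by tangential derivatives.

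Let $\mu(t)=(1+t)^{-3/2}$, and define $t_y$ by $Y(t_y)=y$. While $U$ stays near $U_-$ we have $\phi=1$. Then $\zeta_y$ is constant along particle paths, so $\zeta_y\asymp1$. By \eqref{crude}, (B3) and \eqref{chi}, we have $z\le C\delta^2e^{-c\delta t}$ on $Y$. Hence
\begin{equation}\label{zp}
z(t,y)\le C\delta^2e^{-c\delta t}e^{-k(t-t_y)/2},\qquad|w_1|+|w_2|\le C\delta^{1/2}\mu(t)\quad\text{on }Y .
\end{equation}

Fix $\eps_0$ so small that $|\mathsf c-\sigma|\le\sigma/10$ when $|V|\le\eps_0$. We make the continuity assumptions
\begin{equation}\label{pb}
|V|\le\eps_0,\qquad0<w_3\le\eps_0,\qquad|w_1|\le\delta^{1/3}\mu(t),\qquad|w_2|\le\delta^{1/3}\mu(y),
\end{equation}
and improve each of them. We use that $dp\,\xi_2=du\,\xi_2=0$, while $dp\,\xi_3$ and $du\,\xi_3$ are positive.

\emph{The entropy field.} Let $S=\log(pv^\gamma)$. Then $S_t=\Gamma qkz/(pv)$, so $|\partial_tS_y|\le Cz$. Since $|w_2|\asymp|S_y|$, \eqref{zp} gives $|w_2|\le C\delta^{1/2}\mu(y)$.

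\emph{The forward field.} On the piston $p_y=-u_p'$, so $c\delta^{1/4}\mu\le w_3\le Cb_0\mu$ there. Along the $3$-characteristic leaving the piston at time $t'$, \eqref{john} gives
\[
D_3w_3=-w_3^2+O(B)\big(w_3+\delta^{1/3}\mu(t)\big)+\Theta z,\qquad B=\delta^{1/3}(\mu(t)+\mu(t-t')),
\]
where $\Theta\asymp1$ is positive. The function
\[
\delta^{1/4}\mu(t)\Big(c-C\int_{t'}^t(B+\delta^{1/4}\mu)\Big)
\]
is a positive subsolution, so $w_3\ge c\delta^{1/4}\mu(t)$. Gronwall's lemma gives
\[
w_3\le Cb_0\mu(t')+C\int_{t'}^tz\le Cb_0 .
\]
If the endpoint satisfies $y\le\sigma t/2$, then $t'\ge t/3$, and \eqref{zp} gives $z\le C\delta^2e^{-ct}$ along the whole characteristic. Thus
\begin{equation}\label{w3}
w_3\le Cb_0\mu(t)\qquad\text{for }y\le\sigma t/2 .
\end{equation}

\emph{The backward field.} A $1$-characteristic ending at time $t$ starts on $Y$ after time $t/3$. Along it, $\int z\le C\delta^{1/2}\mu(t)$ by \eqref{zp}. Also
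\[
D_1p=-2\mathsf c\,(dp\,\xi_3)w_3+O(z).
\]
Since $w_3>0$, this gives $\int w_3\le C$. Splitting the characteristic where it crosses the line $y=\sigma t/2$, and using \eqref{w3}, we get $\int|w_2|w_3\le C\delta^{1/2}\mu(t)$. By \eqref{john},
\[
|D_1w_1|\le C|w_1|(|w_1|+|w_2|+w_3)+C|w_2|w_3+Cz .
\]
Gronwall's lemma yields $|w_1|\le C\delta^{1/2}\mu(t)$.

\emph{The amplitude.} Integrating $u_y$ and using $w_3>0$ once more,
\[
\int_0^{Y(t)}|w|\,dy\le C|u(t,Y(t))-u_p(t)|+C\delta^{1/3}\le C(b_0+\delta^{1/4}).
\]
Hence $|V|\le C(b_0+\delta^{1/4})$.

For $b_0$ small and $L$ large, all the inequalities in \eqref{pb} are strictly improved. They hold at the corner by \eqref{zp} and the boundary condition. The solution is therefore global, with bounded gradient. \qed

\begin{thebibliography}{GLS90}

\bibitem[BD75]{BD} J.~B. Bdzil and W.~C. Davis. Time-dependent detonations. Los Alamos report LA-5926-MS, 1975.

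\bibitem[BW22]{BW} P.~Blochas and A.~Wheeler. Majda and ZND models for detonation: nonlinear stability vs. formation of singularities. arXiv preprint, October 2022.

\bibitem[CW03]{CW} G.-Q. Chen and D.~H. Wagner. Global entropy solutions to exothermically reacting, compressible Euler equations. \emph{J. Differential Equations}, 191:277--322, 2003.

\bibitem[CD18]{CD} P.~Clavin and B.~Denet. Decay of plane detonation waves to the self-propagating Chapman--Jouguet regime. \emph{J. Fluid Mech.}, 845:170--202, 2018.

\bibitem[DR20]{DR} V.~Duch\^ene and L.~M. Rodrigues. Stability and instability in scalar balance laws: fronts and periodic waves. arXiv:2006.14236.

\bibitem[Erp62]{Er} J.~J. Erpenbeck. Stability of steady-state equilibrium detonations. \emph{Phys. Fluids}, 5:604--614, 1962.

\bibitem[FR22]{FR} G.~Faye and L.~M. Rodrigues. Exponential asymptotic stability of Riemann shocks of hyperbolic systems of balance laws. arXiv:2207.12686.

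\bibitem[GLS90]{GLS} G.~Gripenberg, S.-O. Londen, and O.~Staffans. \emph{Volterra integral and functional equations}. Cambridge University Press, 1990.

\bibitem[HK22]{HK} K.~Hu and J.~Kuang. Global well-posedness of shock front solutions to one-dimensional piston problem for combustion Euler flows. arXiv:2202.12554.

\bibitem[Joh74]{J} F.~John. Formation of singularities in one-dimensional nonlinear wave propagation. \emph{Comm. Pure Appl. Math.}, 27:377--405, 1974.

\bibitem[JYZ21]{JYZ} S.~Jung, Z.~Yang, and K.~Zumbrun. Stability of strong detonation waves for Majda's model with general ignition functions. \emph{Quart. Appl. Math.}, 79:357--365, 2021.

\bibitem[JY12]{JY} S.~Jung and J.~Yao. Stability of ZND detonations for Majda's model. \emph{Quart. Appl. Math.}, 70:69--76, 2012.

\bibitem[KS04]{KS} A.~R. Kasimov and D.~S. Stewart. On the dynamics of self-sustained one-dimensional detonations: a numerical study in the shock-attached frame. \emph{Phys. Fluids}, 16:3566--3578, 2004.

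\bibitem[Lai19]{Lai} G.~Lai. Detonation wave solution to a 1D piston problem for the Zeldovich--von Neumann--D\"oring combustion model. \emph{J. Differential Equations}, 267:4949--4974, 2019.

\bibitem[LS90]{LS} H.~I. Lee and D.~S. Stewart. Calculation of linear detonation instability: one-dimensional instability of plane detonation. \emph{J. Fluid Mech.}, 216:103--132, 1990.

\bibitem[Lev92]{Le} A.~Levy. On Majda's model for dynamic combustion. \emph{Comm. Partial Differential Equations}, 17:657--698, 1992.

\bibitem[LY85]{LY} T.-T. Li and W.-C. Yu. \emph{Boundary value problems for quasilinear hyperbolic systems}. Duke University Mathematics Series V, 1985.

\bibitem[LA]{LA} Los Alamos report on the effect of a finite reaction zone on detonation velocity, following a suggestion of Kistiakowsky and Peierls. \texttt{sgp.fas.org/othergov/doe/lanl/lib-www/la-pubs/00407674.pdf}.

\bibitem[Sha97]{Sh} G.~J. Sharpe. Linear stability of idealized detonations. \emph{Proc. Roy. Soc. London A}, 453:2603--2625, 1997.

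\bibitem[Tay50]{Ta} G.~I. Taylor. The dynamics of the combustion products behind plane and spherical detonation fronts in explosives. \emph{Proc. Roy. Soc. London A}, 200:235--247, 1950.

\bibitem[TZ11]{TZ} B.~Texier and K.~Zumbrun. Transition to longitudinal instability of detonation waves is generically associated with Hopf bifurcation to time-periodic galloping solutions. \emph{Comm. Math. Phys.}, 302:1--51, 2011.

\bibitem[YZ20]{YZ} Z.~Yang and K.~Zumbrun. Stability of hydraulic shock profiles. \emph{Arch. Ration. Mech. Anal.}, 235:195--285, 2020.

\bibitem[ZY26]{ZY} X.~Zhang and H.~Yu. Existence of detonation wave solutions to the piston problem for the Zeldovich--von Neumann--D\"oring combustion model. arXiv:2605.04836.

\bibitem[Zum12]{Z1} K.~Zumbrun. High-frequency asymptotics and one-dimensional stability of Zel'dovich--von Neumann--D\"oring detonations in the small-heat release and high-overdrive limits. \emph{Arch. Ration. Mech. Anal.}, 203:701--717, 2012.

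\bibitem[Zum16]{Z2} K.~Zumbrun. Recent results on stability of planar detonations. arXiv:1608.08923.

\end{thebibliography}

\end{document}
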